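\documentclass[10pt]{article}
\usepackage{amsmath, geometry, amssymb, amsthm}

\def\bA{\mathbb{A}}
\def\bC{\mathbb{C}}
\def\bG{\mathbb{G}}
\def\bQ{\mathbb{Q}}
\def\bZ{\mathbb{Z}}
\def\Qp{\overline{\bQ}_p}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\cZ{\mathcal{Z}}
\def\fa{\mathfrak{a}}
\def\fe{\mathfrak{e}}
\def\fl{\mathfrak{l}}
\def\fm{\mathfrak{m}}
\def\fq{\mathfrak{q}}
\def\ft{\mathfrak{t}}
\def\C{\mathbf{C}}
\def\ad{\operatorname{ad}}
\def\End{\operatorname{End}}
\def\GL{\operatorname{GL}}
\def\Hom{\operatorname{Hom}}
\def\HT{\operatorname{HT}}
\def\rec{\operatorname{rec}}
\def\rk{\operatorname{rk}}
\def\Spec{\operatorname{Spec}}
\def\tr{\operatorname{tr}}
\def\WD{\operatorname{WD}}
\def\hgt{\operatorname{ht}}
\def\Fss{\mathrm{Frob}\text{-}\mathrm{ss}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
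\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Irreducibility and local-global compatibility for regular algebraic cuspidal automorphic representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $p$-adic Galois representation attached to a regular algebraic cuspidal automorphic representation $\pi$ of $\GL_n$ over a CM or totally real field is irreducible, for every $n$ and every prime $p$. No self-duality is assumed, and there is no condition on the local components of $\pi$ or on the residual representation. The same argument proves local-global compatibility, including the monodromy operator, at every finite place, whether or not it divides $p$.
\end{abstract}

\section{Introduction}

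Fix a prime $p$, an isomorphism $\imath:\Qp\to\bC$, and a CM or totally real field $F$. Harris--Lan--Taylor--Thorne \cite{HLTT} and Scholze \cite{Sch} attach to each regular algebraic cuspidal automorphic representation $\pi$ of $\GL_n(\bA_F)$ a continuous semisimple representation
$$r_{p,\imath}(\pi):G_F\longrightarrow \GL_n(\Qp).$$
They obtain it from a $p$-adic limit. Two expected properties can be lost in such a limit: irreducible representations can become reducible, and monodromy operators can drop in rank. We show that $r_{p,\imath}(\pi)$ has both properties.

\begin{theorem*}[1]
The representation $r_{p,\imath}(\pi)$ is irreducible.
\end{theorem*}

\begin{theorem*}[2]
For every finite place $v$ of $F$, including the places above $p$,
$$\WD(r_{p,\imath}(\pi)|_{G_{F_v}})^{\Fss}\cong\imath^{-1}\rec_{F_v}(\pi_v|\det|_v^{(1-n)/2}).$$
\end{theorem*}

For elliptic modular forms Theorem 1 is due to Ribet \cite{Ri}. Most later work assumes that $\pi$ is polarizable. In that case irreducibility is known when some $\pi_v$ is square integrable \cite{TY}, for a set of $p$ of positive density \cite{PT}, for almost all $p$ when $n\le 6$ \cite{Hui}, and for a set of $p$ of density one under restrictions on the weight \cite{BLGGT} or on $n$ \cite{FW,Dai}. For results without polarizability when $n=3$ or $4$, see \cite{BH,Sha}.

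Varma \cite{Va} proved Theorem 2 up to semisimplification for $v\nmid p$, and bounded the monodromy on the left by that on the right. A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW} did the same for $v\mid p$. Equality is known for polarizable $\pi$ \cite{TY,Ca}. For other $\pi$, cases with $v\nmid p$ have been deduced from potential automorphy theorems, under hypotheses on $\pi$ and $p$ \cite{AN,Ya,Ma}.

We now summarize the proof. By the theorem of Jacquet and Shalika, it is enough to show that each irreducible constituent $r_1$ of $r=r_{p,\imath}(\pi)$ becomes automorphic over a solvable extension. Write $n_1=\dim r_1$ and $\rho^*=\rho^{c,\vee}$. We allow ramification at sequences of Taylor--Wiles primes and pass to the limit along an ultrafilter. In the limit there are characters $\chi$ with arbitrary Hodge--Tate weights. We choose one whose weights are large and positive at half of the infinite places, and large and negative at the others. Put $s=r\otimes\chi$ and $t=r_1\otimes\chi$. There are three steps.

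First, our choice of $\chi$ places the boundary classes of $U(n,n)$ that come from $\pi$ on both sides of the middle degree. With the vanishing theorem of \cite{AHTW}, this forces $s\oplus s^*$ to lie on a full component of the polarized deformation space made of limits of cusp forms. These forms have fixed weight and fixed level at $p$ (Proposition \ref{start}).

Second, we deduce the same for $t\oplus t^*$ (Section \ref{split}). We add an auxiliary automorphic summand and impose Steinberg conditions at many primes, which makes the deformation space irreducible. We move in this space to a point where $t\oplus t^*$ splits off, and then remove the Steinberg conditions. Both the raising and the lowering of the level come from parity arguments with a self-dual module of rank one.

Third, suppose that $r_1$ is not automorphic. Then the boundary of the Shimura variety of $U(n_1,n_1)$ contributes nothing near $t\oplus t^*$, so the patched middle cohomology is Cohen--Macaulay. The Galois action grades it by the weights of the centralizer $\bG_m$ of $t\oplus t^*$. Two Koszul complexes show that a nonzero module cannot have so many consecutive Cohen--Macaulay graded pieces (Proposition \ref{converse}). Keeping track of the level at one place gives Theorem 2.

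Patching without residual hypotheses follows Pan \cite{Pan} and Newton--Thorne \cite{NT}, and we use Sweeting's language of ultraprimes \cite{Sw}. The use of connectedness, and of Steinberg conditions to shrink the reducible locus, comes from \cite{SW,Th15}. Raising the level by duality goes back to Ribet, and lowering Selmer ranks by ramified twisting to Mazur and Rubin. Lemma \ref{ES} is a variant of results in \cite{Ne}. The third step was suggested by the theory of modules of covariants \cite{VdB}. The automorphic results that we use are collected in Section \ref{recall}; several of them are recent preprints.

\tableofcontents

\section{Notation and Conventions}

Until the last section, $F$ is an imaginary CM field with complex conjugation $c$ and maximal totally real subfield $F^+$, and $d=[F^+:\bQ]$. A \emph{solvable extension} is a tower of cyclic CM extensions. We use solvable extensions with prescribed local behaviour, and base change along them \cite{AC}, without comment. Coefficients lie in a finite extension $E$ of $\bQ_p$ with ring of integers $\cO$, which we enlarge when necessary. The cyclotomic character is $\epsilon$, and $r(\pi)=r_{p,\imath}(\pi)$.

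A representation of $G_F$ is \emph{automorphic} if it is a sum $\bigoplus r(\pi_i)$ with each $\pi_i$ regular algebraic and cuspidal. It then determines the multiset $\{\pi_i\}$ \cite{JS}. It is \emph{classical} if moreover $r(\pi_i)\cong r(\pi_i)^*$ for all $i$. A representation $\rho$ of rank $m$ is \emph{polarized} if it extends to a homomorphism $G_{F^+}\to\GL_m\rtimes\{1,\jmath\}$ under which $G_F$ is the preimage of $\GL_m$; here $\jmath$ acts by transpose inverse. Then $G_{F^+}$ acts on $\ad\rho=\mathfrak{gl}_m$. Classical representations are polarized \cite[Theorem 2.1.1]{BLGGT}.

A Weil--Deligne representation $U$ is \emph{generic} if $\Hom(U,U(1))=0$. Its \emph{type} is the Jordan type of its monodromy operator, and types are ordered by dominance. A matrix is \emph{regular} if its eigenvalues are distinct.

We work with germs of rigid analytic spaces over $\Qp$. A \emph{branch} is an irreducible component of a germ. A property holds at a \emph{general point} of an irreducible germ if it holds outside a proper closed analytic subset of a small representative.

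\section{Recollections}\label{recall}

\subsection{Galois representations}

\begin{theorem}[\cite{Va,AHTW}]\label{ss}
The representation $r(\pi)$ is de Rham, with the distinct Hodge--Tate weights predicted by $\pi_\infty$. The isomorphism of Theorem 2 holds at every finite place after semisimplification.
\end{theorem}

Since $\pi_v$ is generic, the monodromy operator $N(\pi_v)$ of its parameter lies in the open orbit among the operators compatible with the underlying Weil representation. If $N(r_v)$ is the operator on the Galois side, it follows that
\begin{equation}\label{ranks}
\rk N(r_v)^j\le \rk N(\pi_v)^j\qquad(j\geq 1),
\end{equation}
and that Theorem 2 is equivalent to equality for all $j$. Both sides are unchanged by base change.

We also use Scholze's theorem for torsion classes \cite{Sch,NT16}. Suppose that $F$ contains an imaginary quadratic field. Then the unramified Hecke algebra of the cohomology of $\GL_k/F$ or of $U(k,k)$, with $p$-power torsion coefficients, carries a Galois determinant modulo a nilpotent ideal. The exponent of this ideal depends only on $k$ and $F$.

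\begin{lemma}\label{regular}
Every open subgroup of $G_{F(\zeta_{p^\infty})}$ contains an element that is regular in $r(\pi)$.
\end{lemma}

\begin{proof}
Let $H$ be the identity component of the Zariski closure of the image of $r(\pi)\oplus\epsilon$. The closure of the given subgroup contains $(\ker\epsilon|_H)^\circ$, because a Hodge--Tate character of a cyclotomic Galois group is a power of $\epsilon$ up to finite order. If the lemma fails, two weights of a maximal torus of $H$ on $r(\pi)$ therefore differ by a rational multiple $j\epsilon$. Evaluating on a Hodge--Tate cocharacter shows that $j$ is a nonzero integer. Then some unramified $\pi_v$ has two Satake parameters with ratio $q_v^j$, which is excluded by \cite{JS}.
\end{proof}

\subsection{Local deformation spaces}\label{local}

Let $q$ not be a root of unity. The variety of pairs $(\Phi,N)\in\GL_m\times\mathfrak{gl}_m$ with $\Phi N\Phi^{-1}=qN$ is reduced of pure dimension $m^2$. Its smooth points are the generic pairs, and $\Phi$ is regular at a general point of each component.

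Let $y$ be a representation of $G_{F_v}$ which is unipotently ramified if $v\nmid p$, and semistable with distinct Hodge--Tate weights if $v\mid p$. Let $Y_v$ be the germ of its framed deformations, required to be semistable if $v\mid p$. After choosing bases of the Weil--Deligne representations, $Y_v$ is smooth over the above variety, so branches correspond. Its dimension is $m^2$, plus $[F_v:\bQ_p]m(m-1)/2$ if $v\mid p$ \cite{Ki,BLGGT}. The deformations of the same type as $y$ form a smooth branch, which we call $B(y)$.

Among semisimple representations, semistability with given Hodge--Tate weights is a Zariski closed condition. On this locus the characteristic polynomial of Frobenius on $\WD$ is a regular function \cite{Ki,WE,AHTW}.

\subsection{Unitary groups}\label{unitary}

From now on $F$ contains an imaginary quadratic field, $F/F^+$ is unramified at all finite places and split above $p$, and there is a crystalline character $\omega$, unramified away from $p$, with $\omega\omega^c=\epsilon^{-1}$. All this holds after a solvable extension. We twist the Galois representations attached to unitary groups by powers of $\omega$, so that $\rho\cong\rho^*$.

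Let $G$ be the definite unitary group of the standard hermitian form of rank $m$, or the quasisplit group $U(k,k)$ with $m=2k$. We use the endoscopic classification \cite{La,Mok,KMSW}, whose remaining inputs are supplied by \cite{AGIKMS,HD}, in the following form. The Galois representation of a discrete cohomological automorphic representation of $G$ is classical, or has two constituents that differ by a nontrivial Tate twist. In the classical case the components at split places are generic and satisfy local-global compatibility \cite{Ca}. Conversely, let $\rho=\bigoplus r(\pi_i)$ be classical, unramified at inert places, with distinct Hodge--Tate weights. It determines a representation of $G(\bA^\infty)$ which is spherical at inert places. Its product with a discrete series of the right weight has multiplicity at most one, and exactly one in the following cases.
\begin{enumerate}
\item There is only one $\pi_i$.
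\item $G$ is definite, $m$ is even, $F$ has even degree over a CM subfield $F_0$, and $\HT_\tau(r(\pi_i))$ depends only on $\tau|_{F_0}$.
\end{enumerate}
For (2), take a Whittaker datum defined over $F_0^+$, and hyperspecial subgroups adapted to it. In the multiplicity formula the finite places contribute trivially, and each archimedean sign occurs an even number of times.

The locally symmetric spaces of $U(k,k)$ are Shimura varieties of abelian type, of complex dimension $D=dk^2$. Let $k\ge2$.

\begin{theorem}[{\cite[\S2]{AHTW}}]\label{vanishing}
Let $\ell\ne p$ split completely in $F$. There is a spherical Hecke operator $T_\ell$, nonzero on generic unramified parameters, which kills $H^i$ for $i<D$ and $H^i_c$ for $i>D$. This holds for all neat levels that are hyperspecial at $\ell$, and all automorphic local systems of $p$-power order.
\end{theorem}

The reference treats constant coefficients and the similitude group. Our spaces are unions of components of those, and the Hochschild--Serre spectral sequence gives local systems at the cost of a fixed power of the operator.

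Let $\tilde F$ be the Galois closure of $F$. For $\tau$ in the CM type of the Shimura datum, let $\rho^\tau$ be the corresponding conjugate of $\rho|_{G_{\tilde F}}$, and put $\rho_\mu=\bigotimes_\tau\wedge^k\rho^\tau$. The Eichler--Shimura relation \cite{We,DHKZ} and the Chebotarev density theorem give the following, after we twist the Galois action by a fixed character.

\begin{theorem}\label{congruence}
On the $\rho$-eigenspace of interior cohomology, each $\gamma\in G_{\tilde F}$ is killed by the characteristic polynomial of $\rho_\mu(\gamma)$.
\end{theorem}

\section{Deformation spaces}

\subsection{Ultraprimes}

Fix a nonprincipal ultrafilter on the positive integers $N$. Assertions involving $N$ are meant for a set of $N$ in the ultrafilter, and \emph{bounded} means bounded independently of $N$. An \emph{ultraprime} $w$ is a sequence of places $w_N$ of $F^+$ that split in $F$. We choose a place of $F$ above each, and use it to restrict representations of $G_F$. Places are regarded as constant sequences.

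Let $\Gamma^+\supset\Gamma$ be the ultrapowers of $G_{F^+}\supset G_F$, and let $\Gamma_\infty\subset\Gamma$ be the kernel of $\epsilon$. A map from $\Gamma$ to a finite set is continuous if it is an ultraproduct of continuous maps, and we pass to profinite targets by taking limits. All representations and cocycles are continuous and unramified outside a finite set of ultraprimes. For a fixed set, the cohomology groups are finite dimensional and satisfy Poitou--Tate duality and the Euler characteristic formula; see \cite[\S2]{Sw}.

If we fix the set and the residual representation, all our representations and cocycles factor through one topologically finitely generated profinite quotient of $\Gamma^+$. By the Chebotarev density theorem, any $g\in\Gamma$ has the same image there as the Frobenius $\phi_w$ of a new ultraprime $w$. At a nonconstant $w$ our representations factor through the tame group, with generators $\phi_w,\sigma_w$ and relation $\phi_w\sigma_w\phi_w^{-1}=\sigma_w^{q_w}$. Here $q_w=\epsilon(\phi_w)\in\bZ_p^\times$.

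\begin{lemma}\label{characters}
Let $\Sigma$ be a finite set of ultraprimes containing the places above $p$. At each prime of $F$ above $\Sigma$, choose a local character which is residually trivial and kills the torsion in the abelianized local group. These characters extend to a residually trivial character $\chi$ of $\Gamma$. Outside $\Sigma$, it ramifies exactly at the chosen primes above a nonempty finite set of ultraprimes $w$, and at these $q_w=1$ and $\chi(\sigma_w)$ has infinite order.
\end{lemma}

\begin{proof}
The classes in $H^1(\Gamma,\bQ_p(1))$ unramified outside $\Sigma$ restrict injectively to $\Gamma_\infty$. Choose finitely many $\phi_w\in\Gamma_\infty$ that detect them. By duality, the sum of the local abelianizations at $\Sigma$ then embeds in the global one, after pro-$p$ completion and modulo torsion. The group of principal units of $\Qp$ is divisible, so the character extends. Now use each Frobenius twice. By duality again, there is a homomorphism to $\bZ_p$ which is trivial at $\Sigma$ and nonzero on every new $\sigma_w$. Multiply $\chi$ by a general character of this quotient.
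\end{proof}

\subsection{Deformation problems}\label{problems}

Let $S$ be a finite set of split places of $F^+$, containing the places above $p$ and places of three other residue characteristics.

\begin{definition}
A \emph{Taylor--Wiles datum} for a representation $z$ is a nonconstant ultraprime $w$ with $q_w=1$, and a decomposition $z|_w=A_w\oplus A'_w$ with $A_w\neq 0$. We require that $\sigma_w$ act trivially on $A'_w$ and by a scalar $\delta_w$ on $A_w$, and that one of the following hold:
\begin{enumerate}
\item[(I)] $\delta_w$ is a principal unit of infinite order;
\item[(II)] $\delta_w=1$, and $\phi_w$ has no eigenvalue common to $A_w$ and $A'_w$.
\end{enumerate}
We write $e_w$ for the projector onto $A_w$.
\end{definition}

\begin{definition}
A \emph{base point} is a semisimple polarized $z:\Gamma\to\GL_m(\cO)$, with a finite set $Q$ of Taylor--Wiles data, satisfying the following conditions. It is unramified outside $S\cup Q$, and at $S$ it is as in \S\ref{local}. Its constituents are irreducible on $\Gamma_\infty$. If $\Gamma^0$ is the kernel of $z\oplus\epsilon$ modulo $p^2$, then some element of $\Gamma^0_\infty=\Gamma^0\cap\Gamma_\infty$ is regular in $z$.
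\end{definition}

We also allow a finite set $P$ of \emph{level raising primes}. At $w\in P$, the representation $z$ is unramified, $q_w$ is not a root of unity, $z(\phi_w)$ is regular, and exactly one ordered pair of its eigenvalues has ratio $q_w$. Then $Y_w$ is the product of a smooth germ with the node $\{N_wf_w=0\}$. Here $N_w$ is the one possible entry of the monodromy operator, and $f_w$ is the ratio of the two eigenvalues minus $q_w$. The \emph{Steinberg branch} is $\{f_w=0\}$.

Let $X^\square$ be the germ of framed polarized deformations of $z$ that are semistable above $p$, unramified outside $S\cup P\cup Q$, and of the form $A_w\oplus A_w'$ at $w\in Q$, with $\delta_w$ allowed to vary. Let $X$ be the reduced germ of their semisimplifications. Near a point $y$, it is the quotient of a slice in $X^\square$ by the centralizer of $y$. Traces generate the invariants \cite{Pr}, so $X$ is a closed subgerm of the space of pseudorepresentations.

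To \emph{enlarge $Q$} is to add data of type II. The old space is cut out in the new one by one equation $\delta_w=1$ for each new $w$.

A \emph{Levi subgroup} $L$ is given by a $*$-stable partition of the constituents of $z$ into blocks. Write $\fl$ for its Lie algebra, and $X_L^\square$ and $Y_L=\prod_{v\in S\cup P}Y_{L,v}$ for the spaces of block diagonal deformations. A point of $X_L^\square$ is \emph{good} if its blocks are irreducible on $\Gamma^0$. For $y$ near $z$ the group $y(\Gamma^0)$ is neat, so each of its subgroups has connected Zariski closure. The blocks of a good point are therefore irreducible and distinct on $\Gamma_\infty^0$.

At $y\in X_L^\square$, let $H^1_Q(\fl(1))$ be the space of classes $\theta\in H^1(\Gamma^+,\fl(1))$ that are unramified outside $S\cup P$ and satisfy $\tr(e_w\theta(\phi_w))=0$ for $w\in Q$. This is dual to the obstruction space relative to $Y_L$. After adding framings at $S\cup P$, which we suppress, $X_L^\square$ is cut out by $\dim H^1_Q(\fl(1))$ equations in a germ smooth over $Y_L$. By the Euler characteristic formula, the dimension of that germ minus the number of equations is
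\begin{equation}\label{virtual}
\dim L+|Q|-d\sum_{\{t,t^*\}}\dim t,
\end{equation}
where the sum is over the pairs of blocks that are not fixed by $*$.

Write $H^1_f$ for the classes that are crystalline above $p$ and unramified at all other ultraprimes. A \emph{summand} $W$ of $\mathfrak{gl}_m$ is an irreducible summand under the group generated by $L$ and $z(c)$. At a good point, and for $W$ outside the centre of $\fl$, the integer $\chi(W)=\dim H^1_f(W)-\dim H^1_f(W^\vee(1))$ is as follows. For the summand containing $\Hom(t',t)$, where $t'\ne t,t^*$, it is
\begin{equation}\label{flow}
\chi(t',t)=\sum_{\tau:F\to\Qp}\#\{(h,h')\in\HT_\tau(t)\times\HT_\tau(t'):h<h'\}-d\dim t\dim t'.
\end{equation}
If all blocks are fixed by $*$, then every $\chi(W)$ is zero. If $t\ne t^*$, the values on $\Hom(t^*,t)$ and $\Hom(t,t^*)$ add up to $d\dim t$. They are equal if the weights of $t$ lie above those of $t^*$ at half of the real places, and below them at the others.

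\begin{definition}
A point $y\in X$ is \emph{rigid} if its Weil--Deligne representations at $S\cup P$ are generic and $H^1_f(\ad y)=0$.
\end{definition}

This is an open condition. Every constituent of a rigid point is fixed by $*$, since a pair $t\neq t^*$ contributes $d\dim t>0$ to the Euler characteristic.

\subsection{Choosing Taylor--Wiles primes}

Each conclusion in this subsection persists when $Q$ is enlarged further.

\begin{lemma}\label{induced}
Given $C$, we can enlarge $Q$ so that the points of $X^\square$ having a constituent that is reducible on $\Gamma^0$ lie in a closed subgerm of dimension at most $|Q|-C$.
\end{lemma}

\begin{proof}
Some element of $\Gamma^0$ is regular. So for $y$ near $z$, each $\Gamma^0$-stable subspace of $y^{ss}$ is close to one of the finitely many such subspaces of $z$. Suppose that a constituent of $y$ splits on $\Gamma^0$ into several summands $V_i$. If $\Gamma_\infty$ fixed each $V_i$, the constituent would be isomorphic to its twist by a nontrivial character of $\Gamma/\Gamma^0\Gamma_\infty$. The same would hold for a subrepresentation of $z$. This is impossible, as the constituents of $z$ are irreducible and distinct on $\Gamma_\infty$.

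Thus some $g$, in a fixed set of representatives for $\Gamma_\infty/\Gamma_\infty^0$, permutes $V_1,\dots,V_j$ cyclically, with $j>1$. Let $\alpha$ be an eigenvalue of $z(g)$ on the subspace corresponding to $V=V_1\oplus\dots\oplus V_j$. Let $w$ be a datum with Frobenius $g$ for which $A_w$ is the generalized $\alpha$-eigenspace. If $\delta_w(y)\ne1$, then $e_w$ is a polynomial in $y(\sigma_w)$ and preserves each $V_i$. The spectrum of $\phi_w$ on $e_wV\neq0$ is then stable under the $j$th roots of unity. This is absurd, as it is close to $\alpha$. So $y$ is unramified at $w$.

Now add $C'$ such data for each pair $(g,\alpha)$. The points in question lie in the spaces obtained by omitting one of these packets. Their dimensions are at most $|Q|-C'$ plus a constant independent of $C'$.
\end{proof}

\begin{lemma}\label{detect}
Let $y\in X_L^\square$ be good, and let $\theta\in H^1(\Gamma^+,\fl(1))$ be nonzero. There is $g\in\Gamma^0_\infty$, regular in $y$ and $z$, with $\tr(\theta(g)y(g))\ne0$.
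\end{lemma}

\begin{proof}
The image of $\Gamma_\infty^0$ under $(z,y,\theta)$ has connected Zariski closure. If the trace vanishes on the regular elements, it therefore vanishes on all of $\Gamma_\infty^0$. The first order deformation of $y|_{\Gamma^0_\infty}$ defined by $\theta$ then has constant trace. It is block diagonal, so it is trivial. Thus $\theta$ is inflated from $\Gamma^+/\Gamma^0_\infty$, with values in the centre of $\fl$ twisted by $\epsilon$. That cohomology group is zero.
\end{proof}

When we add a Frobenius $g$ that is regular in $z$, we add $m$ ultraprimes, one for each eigenvalue. The resulting condition on $\theta(g)$ is orthogonality to the centralizer of $y(g)$, which does not depend on an ordering of eigenvalues. The vanishing of a dual Selmer group is then Zariski open in $y$. Thus primes chosen for one general point of an irreducible germ also serve for general points arbitrarily close to $z$.

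Call $y$ \emph{large} if some element of $\Gamma$ fixing $\tilde F$ has $dm$ multiplicatively independent eigenvalues on $\bigoplus_\tau y^\tau$.

\begin{proposition}\label{generic}
Let $\cZ\subset Y_L$ be a product of irreducible, conjugation invariant, closed subgerms $\cZ_v$. Let $Z\subset X_L^\square$ be an irreducible subgerm over $\cZ$ whose general point is good. After enlarging $Q$, every branch $Z'\supset Z$ of the preimage of $\cZ$ has the following properties.
\begin{enumerate}
\item $H^1_Q(\fl(1))=0$ at a general point of $Z$, and hence of $Z'$.
\item The large points are dense in $Z'$.
\item At a general point of $Z'$, for each summand $W$, either $H^1_f(W)=0$ or $H^1_f(W^\vee(1))=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma \ref{detect} gives (1), even for classes that may ramify above an auxiliary prime $\ell'$ split in $\tilde F$. So the Frobenius classes above $\ell'$ vary freely on $Z'$. By Baire's theorem there is a dense set of points $y$ at which their eigenvalues, the conjugates of these over $\bQ_p$, and $\ell'$ are multiplicatively independent. This gives (2). At such a point $y(\Gamma)$ is Zariski dense in $L$, since its closure contains a maximal torus and is irreducible on each block.

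If $W$ is central in $\fl$, then $H^1_f(W)=0$ by the finiteness of class numbers. Suppose that (3) fails for some other $W$. We show that the generic dimension of $H^1_f(W)$ drops after enlarging $Q$. By (1) the number of branches $Z'$ does not grow, so this suffices.

Take a general $y$ as above, and $0\ne\xi\in H^1_f(W)$. Twisting the Lie algebra of $L\ltimes W$ by $\xi$ gives an extension
$$0\longrightarrow W\longrightarrow\fe\longrightarrow\fl\longrightarrow0.$$
At the old primes, give $W$ and $\fe$ the local condition $H^1_f(W)$, and give $\fl$ the zero condition. At a new prime $w$, the projector $e_w$ lifts to a $\phi_w$-invariant $\tilde e_w\in\fe$. There we allow unramified classes for $W$, and for $\fe$ and $\fl$ we also allow inertia to map into the line of $\tilde e_w$ and $e_w$ respectively. This gives an exact triangle of Selmer complexes.

We claim that the new primes can be chosen to kill the dual Selmer group of $\fe$. Let $\theta\in H^1(\Gamma^+,\fe^\vee(1))$ be nonzero, with image $\xi'$ in $H^1(\Gamma^+,W^\vee(1))$. If $\xi'=0$, Lemma \ref{detect} applies. Otherwise $\xi$ and $\xi'$ restrict to nonzero homomorphisms on $\ker(y\oplus\epsilon)$, because the image of $y\oplus\epsilon$ has reductive Lie algebra, with no invariants in $W$ or $W^\vee(1)$. By the choice of $y$, these two modules have no common constituent over $\bQ_p$. So the joint image of $(\xi,\xi')$ spans a product. Choose $u_1,u_2$ in the kernel with $\xi'(u_1)=0$ and $\xi(u_2)=0$, and let $u$ be their commutator. It acts trivially on $\fe$, and $\theta(u)\in\fl^\vee$ is, up to sign, the functional
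$$x\longmapsto\langle\xi'(u_2),x\,\xi(u_1)\rangle .$$
This is nonzero for suitable $u_1,u_2$. For suitable $g\in\Gamma_\infty^0$, with $g$ and $gu$ regular, it is nonzero on an eigenprojector of $y(g)$. One of the Frobenius elements $g$ and $gu$ then detects $\theta$. This proves the claim.

It follows that the deformations of $y$ in $X_L^\square$ that are constant at the old primes form a smooth space. It also follows that its tangent space surjects onto $H^1_f(W^\vee(1))^\vee$, by the map that sends a tangent vector to the obstruction to extending $\xi$ along it. The target is nonzero, so $\xi$ does not extend. Hence $\dim H^1_f(W)$ is smaller at nearby points.
\end{proof}

\begin{proposition}\label{rigid}
After enlarging $Q$, we have $\dim X\le|Q|$, and a general point of each branch of dimension $|Q|$ is rigid.
\end{proposition}

\begin{proof}
Call a branch $C$ bad if $e(C)=\dim C-|Q|\ge0$ and its general point is not rigid. Let $b(C)$ be the number of constituents of a general point, and $L$ the Levi subgroup they define. By Lemma \ref{induced} we may assume that this point is good. Apply Proposition \ref{generic} to a lift $Z\subset X_L^\square$ of each bad $C$, and to each branch $\cZ$ of $Y_L$ containing its image. We claim that the lexicographic maximum $(e,b)$ over the bad branches decreases.

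Let $C'$ be a bad branch of the new space with $e(C')\ge e$. Its intersection with the old space contains a branch $C$ with $e(C)=e(C')=e$. This branch is bad, since rigidity is open, and $b(C')\le b(C)$. If equality holds, then $C'$ lies in the image of one of the $Z'$. By (\ref{virtual}), that image has dimension $|Q|-\sum(d\dim t-1)$. As $d\ge 2$, all blocks are fixed by $*$, and $C'$ is the whole image. Its general point is then generic at $S\cup P$. It is rigid by Proposition \ref{generic}(3), since every $\chi(W)$ is zero. This contradiction proves the claim.
\end{proof}

\section{Limits of automorphic points}

\subsection{Families}

Let $\Delta_{w_N}$ be the maximal $p$-power quotient of the multiplicative group of the residue field at $w_N$. Put $\Lambda_N=\cO[\prod_{w\in Q}\Delta_{w_N}]$, a quotient of $\Lambda=\cO[[\delta_w-1:w\in Q]]$. Consider the pseudodeformation ring of the reduction of $z$, allowing ramification above the rational primes that ramify in $F$ or lie below $S\cup P_N\cup Q_N$. It has a bounded number of generators \cite[\S2]{NT}. Tensor it with $\Lambda_N$. For each $w$ of type II, adjoin a factorization of the characteristic polynomial of $\phi_w$ congruent to the one given by $z$. Write the resulting ring as a quotient of
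$$R_N=\Lambda_N[[x_1,\dots,x_g]],\qquad\mbox{and put}\qquad R=\Lambda[[x_1,\dots,x_g]].$$
We take the $x_i$ to be polynomials in Frobenius coefficients and in the adjoined coefficients, so that they also define Hecke operators. The germ $X$ embeds in $\Spec R[1/p]$, which is regular of dimension $|Q|+g$.

A \emph{function} is a sequence $h=(h_N)$ in the compact ring $R$. It acts on objects of level $N$ through $h_N$, and on $\Spec R[1/p]$ through its limit. For $w$ of type I put $h_w=\delta_w-1$. For $w$ of type II, let $h_w$ be the product of the resultants of the characteristic polynomial on $A_w$ with those on $A'_w$ and $A'_w(\pm1)$. Then $h_w(z)\ne0$.

A \emph{Galois point} of level $N$ is a semisimple polarized representation of $G_F$ over $\Qp$ with the following properties. It has the same reduction and Hodge--Tate weights as $z$. It is semistable above $p$, unipotently ramified at the rest of $S\cup P_N$, and unramified outside $S\cup P_N\cup Q_N$. At $Q_N$ it is equipped with decompositions $A_w\oplus A'_w$ as above, with $\delta_w$ a character of $\Delta_{w_N}$, which define a point of $R_N$ at which $h_w\ne0$.

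A \emph{family} $\cF$ is a sequence of sets $\cF_N$ of Galois points. Its \emph{closure} $V(\cF)\subset\Spec R[1/p]$ is defined by the limits of the functions that vanish on it. We use three formal properties.
\begin{enumerate}
\item[(a)] The closure of a finite union is the union of the closures. In particular, discarding the points with $h=0$ does not change the closure where $h\ne0$.
\item[(b)] Suppose that the points carry extra structure, such as a decomposition into summands, which is described by a finite ring extension with a bounded number of module generators. Then every point of the closure carries that structure. Indeed, by the determinant trick the limiting ring map is finite with nilpotent kernel.
\item[(c)] The closure of a product of families is the product of the closures, since the rings of functions are flat over $\cO$.
\end{enumerate}

\begin{lemma}\label{closure}
Near $z$, the set $V(\cF)$ is contained in $X$. Let $y\in V(\cF)$ be rigid.
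\begin{enumerate}
\item $V(\cF)$ is unramified over $\Lambda[1/p]$ at $y$.
\item Suppose that $w\in Q$ and that $e_w$ commutes with $y(\Gamma)$. There is a function $h$ with $h(y)\ne0$ such that $e_w$ commutes with $G_F$ at every point of $\cF$ with $h\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cA_N$ be the image of $R_N[G_F]$ in the product of the matrix algebras of the points of $\cF_N$. It is a Cayley--Hamilton algebra with a bounded number of module generators, by Shirshov's theorem (compare \cite{WE}). Let $\cA$ be the limit. Its finite quotients are subquotients of lattices in semistable representations with bounded weights. By Liu's theorem \cite{Liu}, every finite dimensional $\cA[1/p]$-module is semistable above $p$. The relation $\sigma_w=1+(\delta_w-1)e_w$ holds in $\cA[1/h_w]$, and being polarized is a closed condition. This gives the first assertion.

The completion of $\cA$ at $y$ is a generalized matrix algebra. The generators of its off-diagonal part give nonzero extensions between distinct constituents of $y$ \cite[\S1.5]{BC}. These are semistable above $p$ and unramified at $Q$. Since $y$ is generic at $S\cup P$, they lie in $H^1_f$, and by Shapiro's lemma they contribute to $H^1_f(\ad y)=0$. So the completion is a product of matrix algebras. A tangent vector relative to $\Lambda$ now gives a class in $H^1_f(\ad y)$, which proves (1).

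For (2), let $J_N$ be $h_w^2e_w\cA_N(1-e_w)$, or the analogous module with the idempotents exchanged. There is a function $h'$ with $h'(y)\neq0$ such that $h'J_N\subset\fm^j\cA_N$ for each fixed $j$. Multiplying on both sides gives $h'h_w^2J_N\subset\fm^jJ_N$. As $J_N$ has a bounded number of generators, the determinant trick gives $h$.
\end{proof}

Let $\cT$ be the closure of the family of all classical points, and $I$ its ideal. A point of $\cT$ stays in $\cT$ when $Q$ is enlarged, because the algebra of factorizations is finite free, and \'etale where $h_w\ne0$.

\subsection{Automorphic components}

The next lemma is a form of Tate's trace construction for complete intersections.

\begin{lemma}\label{trace}
Let $M$ be an $R_N$-module, finite over $\Lambda_N$ and killed by $f_1,\dots,f_g$. Put $J=\det(\partial f_i/\partial x_j)$. Let $\varphi$ be an $R_N$-linear endomorphism of $M$ that factors $\Lambda_N$-linearly through a finite free $\Lambda_N$-module. There is $u\in R_N/(f)$, a sum of values of $R_N$-linear maps $M\to R_N/(f)$, such that
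$$u(\rho)=J(\rho)\tr(\varphi\mid M_\rho)$$
at every $\Qp$-point $\rho$ of $R_N/(f)$. Here $M_\rho$ is the generalized eigenspace.
\end{lemma}

\begin{proof}
Write $f_i(x)-f_i(x')=\sum_jb_{ij}(x_j-x_j')$, and put $b=\det(b_{ij})$. Let $x$ and $x'$ act on the two factors of $R_N/(f)\otimes_{\Lambda_N}M$. There $b(x_j-x_j')=0$. So $m\mapsto(1\otimes\lambda)(b(1\otimes m))$ is $R_N$-linear for each $\lambda\in\Hom_{\Lambda_N}(M,\Lambda_N)$. Write $\varphi=\sum\lambda_i(\cdot)m_i$, and put $u=\sum(1\otimes\lambda_i)(b(1\otimes m_i))$. Then $u(\rho)$ is the trace of $b(x(\rho),x')\varphi$ on the fibre of $M$ over $\Lambda_N$. The operator $b(x(\rho),x')$ kills the other generalized eigenspaces, and has eigenvalue $J(\rho)$ on $M_\rho$.
\end{proof}

For the rest of the paper, either $z$ is irreducible, or $m$ is even and the weights of each constituent of $z$ satisfy condition (2) of \S\ref{unitary}.

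Let $M_N$ be the module of $\cO$-valued automorphic forms on the definite unitary group, of the weight given by $z$, localized at the reduction of $z$. The level is Iwahori above $p$ and at $P_N$, and pro-unipotent Iwahori at the rest of $S$. At $w\in Q_N$, it is the kernel of the map from the parahoric of type $(\dim A_w,\dim A'_w)$ to $\Delta_{w_N}$ given by the determinant of the first block. Elsewhere it is hyperspecial. Then $M_N$ is finite free over $\Lambda_N$.

There is a function $h$ with $h(z)\ne0$ and the following properties. The eigensystems in $M_N$ with $h\ne0$ are exactly the classical points with $h\ne0$. Their generalized eigenspaces are eigenspaces of bounded dimension, and $h$ kills all other generalized eigenspaces. Indeed, at $Q$ this is the usual computation with Jacquet modules where $h_w\neq 0$, which gives local multiplicity one (compare \cite[\S5]{Th12}). There remain three kinds of unwanted representations: those with two constituents differing by a Tate twist, those with non-unipotent inertia at $S$, and the classical ones not covered by \S\ref{unitary}. By (a), (b) and \S\ref{local}, their closure does not contain $z$.

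\begin{proposition}\label{RT}
Let $y\in\cT$ be rigid and near $z$.
\begin{enumerate}
\item There is a function $u$ with $u(y)\ne0$ such that every Galois point with $u\ne0$ is classical.
\item Near $y$ we have $\cT=X$, and this space is \'etale over $\Lambda[1/p]$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{closure}(1), there are functions $f_1,\dots,f_g$ that vanish on all Galois points and have $J(y)\ne0$. After multiplication by $h$, they kill $M_N$. Apply Lemma \ref{trace} with $\varphi=1$. By (a), $y$ lies in the closure of a classical family with constant multiplicity $e\geq1$, so $u(y)=eJ(y)\ne0$. Also $u$ multiplies the annihilator of $M_N$ into $(f)$. Hence $uh$ vanishes at every Galois point that is not classical, and $I=(f)$ near $y$. Finally, $X$ is unramified over $\Lambda[1/p]$ at the rigid point $y$, and contains $\cT$.
\end{proof}

An \emph{automorphic component} is a branch of $X$ that lies in $\cT$ and has a rigid general point. When $Q$ is enlarged, it is contained in a unique automorphic component of the new space.

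\subsection{Patched modules}

For complexes $C_N$ of finite free $R_N$-modules, let $\C$ be the inverse limit over $j$ of the ultraproducts of the $C_N/\fm^j$. Its terms are flat over $R$ \cite[Lemma 4.4.3]{Pan}, though they need not be finitely generated. Chain maps and homotopies pass to the limit. We use the acyclicity lemma in the following form.
\begin{enumerate}
\item[($*$)] If a complex over a Cohen--Macaulay local ring has Tor-amplitude in degrees $\ge i$, then its local cohomology along an ideal $\fa$ lies in degrees $\ge i+\hgt\fa$. In particular, so does its cohomology if that is killed by a power of $\fa$.
\end{enumerate}

\begin{proposition}\label{module}
Assume the conclusion of Proposition \ref{rigid}. Let $y\in\cT$ be near $z$, with regular Frobenius on its Weil--Deligne representations at $S\cup P$. There is a finitely generated module $M$ over $\widehat\cO_{X,y}$ with the following properties.
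\begin{enumerate}
\item $M$ is zero or Cohen--Macaulay of dimension $|Q|$, and $M\cong\Hom(M,\omega_X)$.
\item On a branch of dimension $|Q|$, its generic rank is one if the branch lies in $\cT$, and zero otherwise.
\item Let $w\in P$, and let $\fq$ be a prime at which $X$ is a node. Suppose that one branch is unramified at $w$, has $f_w$ as a uniformizer, and lies in $\cT$, and that the other is generically ramified at $w$. Then $M_\fq$ is free of rank one. In particular the other branch lies in $\cT$.
\end{enumerate}
\end{proposition}

\begin{proof}
The Koszul complex of the $x_i\otimes1-1\otimes x_i$ on $R_N\otimes_{\Lambda_N}M_N$ is a free resolution $C_N$ of $M_N$, in degrees $[-g,0]$. Let $M'=H^0(\C_y)$. Choose functions $f_1,\dots,f_g$ that kill $M_N$, form a regular sequence in $R_y$, and generate $I$ at the generic points of the components of $\cT$ of dimension $|Q|$. By Proposition \ref{RT}, the ring $A=R_y/(f)$ is reduced at those points.

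Let $\mathbf t$ lift a system of parameters of $A$. By ($*$), $\C_y/\mathbf t$ is a flat resolution of $M'/\mathbf t$ over $R_y/\mathbf t$. Computing $\mathrm{Tor}_g(M'/\mathbf t,A/\mathbf t)$ in two ways gives an injection
$$M'/\mathbf t\longrightarrow \C^{-g}\otimes A/\mathbf t .$$
Its coordinates come from $R_N$-linear maps $\lambda:M_N\to R_N/(f)$. To see this, extend an element of $M_N$ to a chain map from the Koszul complex of $f$ to $C_N$, and take the top component.

Each such $\lambda$ induces a linear form on each eigenspace. If the eigenspaces with $h\ne0$ have dimension at most $e$, then
\begin{equation}\label{minors}
h\sum_{\sigma\in S_{e+1}}\mathrm{sgn}(\sigma)\,\lambda_1(m_{\sigma1})\cdots\lambda_e(m_{\sigma e})\,m_{\sigma0}=0\qquad(m_0,\dots,m_e\in M_N).
\end{equation}
Map $M'$ to a product of copies of $A$ by all limits of such $\lambda$. The image is killed by $I$, and has generic ranks at most $e$. So it embeds in a finite product, and is finitely generated. The kernel lies in $\mathbf tM'$. Thus $M'/\mathbf t$ has finite length, and the completion of $\C_y$ resolves a finitely generated module $\widehat M$ of projective dimension at most $g$. It is Cohen--Macaulay and generically killed by the ideal of $X$, hence an $\widehat\cO_{X,y}$-module.

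Compose the Petersson pairing with the automorphism $g\mapsto\bar g$ of the unitary group, which is transpose inverse at split places, and with the Atkin--Lehner operators. We get a $\Lambda_N$-valued pairing on $M_N$, perfect up to a bounded power of $p$. For this pairing $R_N$ is self-adjoint, as are the Bernstein generators $\theta_{v,i}$ of the Hecke algebras at $S\cup P$ and the generators $T_i$ at $P$. So $C_N$ is self-dual up to bounded isogeny. The pairing on the finite dimensional cohomology of the fibre of $\C$ at $y$ is then perfect, as one sees from elementary divisors. Hence $\widehat M\cong\mathrm{Ext}^g(\widehat M,\widehat R_y)=\Hom(\widehat M,\omega_X)$.

The $\theta_{v,i}$ split $\widehat M$ orthogonally, according to orderings of the Frobenius eigenvalues. The projectors are defined on an \'etale neighbourhood of $y$. Call an ordering dominant if any two eigenvalues with ratio $q_v$ occur in the same order as for a Steinberg representation. In a generic representation with regular Frobenius, every ordering has multiplicity at most one, and a dominant ordering has multiplicity one. So (\ref{minors}) holds with $e=1$ on each summand. Let $M$ be a dominant summand. Lemma \ref{trace}, applied to its projector, gives a map to $A$ that is nonzero on any given component of $\cT$ of dimension $|Q|$. This proves (1) and (2).

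For (3), choose the ordering so that the linked eigenvalues at each $w\in P$ are adjacent. Let $M^\flat$ be the summand in which those at $w$ are interchanged. That ordering occurs only in representations unramified at $w$. So $M^\flat$ is killed by the functions $\tr(\gamma(\sigma_w-1))$, and $M^\flat_\fq$ is supported on the unramified branch. The intertwiner $\iota=T_i\theta_{w,i}-\theta_{w,i}T_i$ exchanges $M$ and $M^\flat$. It is minus its own adjoint, and $\iota^2$ is a unit times $f_w$.

If $M_\fq$ is not free, it is the orthogonal sum of its parts on the two branches. Its unramified part and $M^\flat_\fq$ are then self-dual lines over a discrete valuation ring. The two maps between them given by $\iota$ are adjoint up to sign, so they have the same valuation. Their product has valuation one, a contradiction.
\end{proof}

\section{Boundary cohomology}\label{boundary}

In this section $z=s\oplus s^*$ and $P=\emptyset$. Here $s=r'\otimes\chi$, where $r'$ is a representation of $G_F$ of rank $k\ge2$. The character $\chi$ comes from Lemma \ref{characters}; it is crystalline above $p$ and unramified at the rest of $S$. The data of type I are its remaining ramified primes, with $A_w=s$. We assume:
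\begin{enumerate}
\item[(S1)] $z$ is generic above a prime $\ell$ as in Theorem \ref{vanishing};
\item[(S2)] $\chi$ has Hodge--Tate weight $b$ at both embeddings above half of the real places, and $-b$ at the other embeddings, where $b$ is large enough to separate the weights of $s$ from those of $s^*$.
\end{enumerate}

Let $C_c\to C\to C_\partial$ be the triangle of compactly supported, ordinary and boundary cohomology of $U(k,k)$. We use the weight and level of $M_N$, and localize at the reduction of $z$. These are complexes of Hecke modules \cite{NT16}, perfect over $\Lambda_N$. Hence they are perfect over $R_N$, of bounded amplitude, and they patch to $\C_c\to\C\to\C_\partial$. We may assume that $T_\ell\in R$. We record three facts.

\begin{enumerate}
\item[(B1)] Near $z$, the Tor-amplitude of $\C_c$ is in degrees $\le D$, and that of $\C$ is in degrees $\ge D-g$. Indeed, a bounded power of $T_\ell$ on $C_c$ factors through $\tau_{\le D}C_c$. Apply the same remark to the $\Lambda_N$-dual of $C$, which is its $R_N$-dual shifted by $g$.
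\item[(B2)] Near $z$, the map $\C_c\to\C$ factors through a complex $\mathbf H$ in degrees $\le D$ on which each element of $I$ is null-homotopic. Indeed, up to a power of $T_\ell$ the map $C_c\to C$ factors through the interior cohomology $H^D_![-D]$. This is torsion free up to $T_\ell$, so it is killed by $hI$, with $h$ as in the definite case. Let $\mathbf H$ be its patched free resolution.
\item[(B3)] After setting $\delta_w=1$ at a datum $w$ of type II, the patched complexes near $z$ are those of hyperspecial level at $w$, with scalars extended to the algebra of factorizations. Indeed, as $q_w=1$, the Iwahori--Hecke algebra becomes the group algebra of $\bZ^{2k}\rtimes S_{2k}$. Up to bounded torsion the two levels are obtained by taking invariants under the two Weyl groups, and the assertion is \'etale descent over $h_w\ne0$.
\end{enumerate}

\subsection{From boundary classes to cusp forms}

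\begin{proposition}\label{start}
If $r'=r(\pi)$ with $\pi$ cuspidal, then $\dim_z\cT\ge|Q|$. After enlarging $Q$, there is an automorphic component through $z$.
\end{proposition}

\begin{proof}
The second assertion follows from the first and Proposition \ref{rigid}. Suppose that the first fails, so that $\hgt I_z>g$. Localize at $z$. The map $\mathbf H\to\C$ factors through $R\Gamma_I\C$, which lies in degrees $>D$ by (B1) and ($*$). So $\C_c\to\C$ is zero, and
$$\C_\partial\cong\C\oplus\C_c[1].$$
Make $E$ a $\Lambda$-module through $z$. The first order deformation $\delta_w(1+\varepsilon\log\delta_w)$ of this module gives a Bockstein map
$$\beta:H^{D-1}(\C_\partial\otimes_\Lambda E)\longrightarrow H^D(\C_\partial\otimes_\Lambda E).$$
It vanishes on the summand $\C_c[1]$, by (B1). The local cohomology of $\C\otimes_\Lambda E$ at $z$ lies in degrees $\ge D$, by ($*$). Therefore $\beta$ kills every class that comes from a complex with cohomology of finite length. We construct such a class that it does not kill. By (B3), we may ignore the data of type II.

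The Siegel stratum is open in the boundary. Its compactly supported cohomology maps to $C_\partial$, which maps to its ordinary cohomology. Take the part of this stratum on which the diamond character $\delta$ acts through the determinant of $\GL_k$ at the chosen places. It is a torus bundle over a locally symmetric space $X_{\GL_k}$ whose level is independent of $N$.

By (S2), the weight of $\pi\otimes\chi$ occurs in the cohomology of the fibre for the Kostant representative that has length $k^2$ at half of the real places and length $0$ at the others. No other Kostant constituent has the same central character. So the centre of the Levi at $p$ splits this constituent off, up to a bounded power of $p$. Modulo any fixed power of $p$, multiplication by $\chi\circ\det$ removes both $\delta$ and the weight of $\chi$ from the coefficient system. We obtain Hecke equivariant morphisms
$$K_c\longrightarrow\C_\partial\otimes_\Lambda E\longrightarrow K.$$
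Here $K_c$ and $K$ are the compactly supported and ordinary cohomology of $X_{\GL_k}$ in the weight of $\pi$, shifted by $D/2$, with Hecke action twisted by $\chi$. (We suppress the fixed twist by $\omega$.) They have finite dimensional cohomology, and the composite is the natural map.

On $K$, the Bockstein map is cup product with $\log\delta\circ\det$. This class is pulled back from the torus whose fundamental group is a group of units. On a unit $x$, it equals $\pm\sum_\tau\HT_\tau(\chi)\log\tau(x)$. By (S2) and Dirichlet's theorem, it is not zero.

The $\pi$-part of the cohomology is the tensor product of the cohomology of this torus with a factor coming from $\mathrm{SL}_k$. That factor is nonzero in all degrees from $dk(k-1)/2$ to $dk(k-1)/2+d(k-1)$ \cite{Cl}. This range contains $D/2-1$. A nonzero class of this factor in that degree lifts to $K_c$, and its cup product with $\log\delta\circ\det$ is nonzero. This is the required contradiction.
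\end{proof}

\subsection{From cusp forms to boundary classes}

Now let $r'$ be irreducible. Fix $v_0\in S$, and let $\nu$ be the type of $z$ at $v_0$. Change the level at $v_0$ to the parahoric whose block sizes are the transpose of $\nu$. A generic Iwahori-spherical representation has invariants under it exactly when its type is at most $\nu$. Facts (B1)--(B3) still hold. We say that $r'$ is \emph{$\nu$-automorphic} if $r'=r(\pi')$, and the sum of the parameters of $\pi'$ at the two places above $v_0$ has type at most $\nu$.

\begin{lemma}\label{acyclic}
\begin{enumerate}
\item Given an irreducible point of $X$, some function that is nonzero there kills $H^*(C_\partial)$.
\item If $r'$ is not $\nu$-automorphic, then the fibre of $\C_\partial$ is acyclic at all points near $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Filter the boundary by its strata. Consider one with Levi $\prod\GL_{k_i}\times U(k',k')$. Scholze's theorem writes the determinant on its Hecke algebra as $\mathsf D'\prod \mathsf D_i\mathsf D_i^*$, modulo a nilpotent ideal of bounded exponent. Such a factorization persists in the limit, as in (b). This proves (1).

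For (2), specialize $\Lambda$ at $z$ and work modulo a slowly growing power of $p$. As $z$ has two constituents, only the Siegel stratum can contribute at $z$, with $\mathsf D_1$ specializing to $s$ or $s^*$. Ignore the data of type II, by (B3). The parts of the stratum are indexed by double cosets. At $w$ of type I, the coset gives an integer $0\leq i\leq k$, the rank of the block of $\GL_k(F_w)$ on which $\delta_w\circ\det$ acts. Comparing $\det \mathsf D_1$ with the central character gives $\delta_w^i=\delta_w^k$ for $s$, and $\delta_w^i=1$ for $s^*$. So $i=k$ for all $w$, or $i=0$ for all $w$.

In either case we can untwist by $\chi$, as above. We are left with finitely many spaces $X_{\GL_k}$ and lattices in algebraic coefficient systems, all independent of $N$. By Franke's theorem \cite{Fr} and the hypothesis, neither $r'$ nor $r'^*$ occurs in their rational cohomology. Their integral cohomology is finitely generated, so it is killed by a Hecke operator that is nonzero at the eigensystem in question. Hence the fibre at $z$ is acyclic.

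The elementary divisors of the integral fibre at $z$ are then bounded, so some power $p^j$ is null-homotopic on it. The same homotopy shows that the rational fibre is acyclic at any point congruent to $z$ modulo $p^{j+1}$.
\end{proof}

\begin{lemma}\label{ES}
Let $(\rho^\tau)$ be a homomorphism from a group $H$ to $\prod_\tau\GL_{2k}(\Qp)$ with Zariski dense projective image. Let $V$ be a finite dimensional representation on which each $\gamma\in H$ is killed by the characteristic polynomial of $\rho_\mu(\gamma)$. Then $V$ is a direct sum of copies of $\rho_\mu$.
\end{lemma}

\begin{proof}
Replace $H$ by the Zariski closure of its image in $\prod\GL_{2k}\times\GL(V)$. A Levi subgroup of $H$ is the product of $G=\prod\mathrm{SL}_{2k}$ and its centralizer. For $x$ in the centralizer and general $g\in G$, the matrix $\rho_\mu(xg)$ is regular. It follows that the weights of $G$ on $V$ are weights of the minuscule representation $\rho_\mu$, and that $x$ acts by the scalar $\rho_\mu(x)$. This proves the lemma for the Levi subgroup.

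The Lie algebra of the unipotent radical is a $G$-submodule of $\End V$, on which the centre of $G$ acts trivially. If it is nonzero, it contains some $Y\ne0$ fixed by a maximal torus. For general $g$ in the torus, $g\exp Y$ is not semisimple, yet is killed by a separable polynomial.
\end{proof}

\begin{proposition}\label{converse}
Put $a=dk/2$. Suppose that there are large points $y=s'\oplus s'^*$ of $X$ arbitrarily near $z$ with the following properties.
\begin{enumerate}
\item $s'$ is irreducible on $\Gamma^0$, and $y$ is generic at $S$, of type $\nu$ at $v_0$.
\item $X^\square$ is smooth at $y$, and $H^1_f$ has dimension $a$ for both $\Hom(s'^*,s')$ and $\Hom(s',s'^*)$.
\item There are rigid points of $\cT$ arbitrarily near $y$.
\end{enumerate}
Then $r'$ is $\nu$-automorphic.
\end{proposition}

\begin{proof}
Suppose not, and choose $y$ so near $z$ that Lemma \ref{acyclic}(2) applies. The centralizer of $y$ is $\bG_m$. A slice at $y$ has invariant coordinates, together with $X_1,\dots,X_a$ and $Y_1,\dots,Y_a$ of opposite nonzero weights. Let $\cB=\bigoplus\cB_j$ be the graded ring spanned by the homogeneous power series, with $\deg X_i=1$ and $\deg Y_i=-1$. Then $\cB_0=\widehat\cO_{X,y}$ is a normal domain. The universal representation $\rho$ has diagonal blocks in $\cB_0$ and off-diagonal blocks in $\cB_{\pm1}$. Its reducible locus is defined by $\ft=(X_iY_j)$, which has height $2a-1$.

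By (3) and Proposition \ref{RT}, we have $\cT=X$ near $y$, of dimension $|Q|$. Near $y$, only classical points of type at most $\nu$ at $v_0$ contribute to $\cT$. Indeed, the Frobenius eigenvalues of a limit of points of type $\nu'$ can be arranged in segments of lengths $\nu'$. At a generic point of type $\nu$, this forces $\nu'\le\nu$.

\emph{The patched module.} The completions of $\C_c$ and $\C$ at $y$ are isomorphic. By (B1) and (B2), this complex has Tor-amplitude in $[D-g,D]$, and $I$ kills it. By ($*$) it has one cohomology group $M$, in degree $D$. The same holds after reduction modulo a lift of any part of a system of parameters of $\cB_0$. So $M$ is a torsion free $\cB_0$-module with $\ft$-depth at least $2a-1$. We do not need it to be finitely generated.

We claim that $M/\fm_yM\ne0$. Take a rigid irreducible point $y'$ near $y$. By Theorem \ref{vanishing} and Lemma \ref{acyclic}(1), a function $h$ with $h(y')\ne0$ kills $H^*(C_\partial)$, the groups $H^i(C)$ for $i\ne D$, and the torsion in $H^D(C)$. Since $C$ is perfect over the Gorenstein ring $\Lambda_N$, a bounded power of $h$ on the torsion free quotient of $H^D(C)$ factors through a free $\Lambda_N$-module. The point $y'$ lies in the closure of a family of irreducible classical points, and by \S\ref{unitary} these occur in $H^D(C)$ with bounded positive multiplicity. As in Proposition \ref{RT}, Lemma \ref{trace} gives maps $H^D(C_c)\to R_N/(f)$ whose limit is nonzero at $y'$. So $H^D(\C_c)_y$ has a nonzero finitely generated quotient, which proves the claim.

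\emph{The Galois action.} Let $\tilde\Gamma\subset\Gamma$ be the subgroup fixing $\tilde F$. It acts on $M$. At a prime of $\cB_0$ not containing $\ft$, the representation $\rho$ is irreducible. It is irreducible on every subgroup of finite index, since $s'$ and $s'^*$ are irreducible and distinct there. As $y$ is large, the closure of the image of $\tilde\Gamma$ in $\prod_\tau\GL_{2k}$ contains a maximal torus. So it is the whole group, and $\rho_\mu$ is absolutely irreducible at that prime.

Generating a dense subgroup of a semisimple group is a Zariski open condition \cite[Proposition 8.2]{AB}. So there is a function $h'$, nonzero in $\cB_0$, such that Lemma \ref{ES} applies at all classical points with $h'\ne0$. By Theorem \ref{congruence}, the multilinear Cayley--Hamilton identity for $\tr\rho_\mu$ holds on $H^D_!$ after multiplication by a function that is nonzero in $\cB_0$. By (B2), and because $M$ is torsion free, it holds on $M$. Over the fraction field of $\cB_0$, the Cayley--Hamilton quotient is central simple \cite[Theorem 2.22]{Ch}. Hence $\cB_0[\tilde\Gamma]$ acts on $M$ through its image under $\rho_\mu$.

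Grade the standard basis of $\rho_\mu$ by the number $j\in[0,2a]$ of factors taken from the first block. Let $\cD$ be the algebra of matrices whose entries from degree $j'$ to degree $j$ lie in $\cB_{j-j'}$. It contains the image of $\cB_0[\tilde\Gamma]$, with equality away from $\ft$. Since $M$ has $\ft$-depth at least two, it is a $\cD$-module. Choose a diagonal idempotent in each degree. We get summands $M_0,\dots,M_{2a}$, of which $M$ is a finite sum of copies, and commuting maps
$$X_i:M_{j-1}\to M_j,\qquad Y_i:M_j\to M_{j-1}.$$

\emph{Two Koszul complexes.} For $j\ge a$, the $X_i$ give a complex
$$0\to M_{j-a}\to M_{j-a+1}^{\oplus a}\to\dots\to M_{j-1}^{\oplus a}\to M_j\to0 .$$
The $Y_i$ give homotopies showing that $\ft$ kills its cohomology. It has $a+1$ terms, each of $\ft$-depth at least $2a-1\ge a+1$. So it is exact, and $M_j=\sum X_iM_{j-1}$ for $j\ge a$. In the same way $M_j=\sum Y_iM_{j+1}$ for $j\le a$. Thus $M_a=\ft M_a$, and $M_a$ generates all the $M_j$. So $M=\ft M$, contrary to the claim.
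\end{proof}

\section{Splitting off a constituent}\label{split}

In this section we assume that $\pi$ stays cuspidal, and that the constituents of $r=r(\pi)$ stay irreducible, over every solvable extension. By Lemma \ref{regular}, $r$ is multiplicity free on $G_{F(\zeta_{p^\infty})}$, so its constituents are irreducible on that group too.

\begin{proposition}\label{main}
Let $r_1$ be a constituent of $r$ of dimension $n_1\ge2$, and let $v$ be a finite place of $F^+$. After a solvable extension, $r_1=r(\pi_1)$ for a cuspidal $\pi_1$. Moreover, there is a split place $v_0$ above $v$ such that
$$\sum_{\tilde v\mid v_0}\rk N(\pi_{1,\tilde v})^j\le\sum_{\tilde v\mid v_0}\rk N(r_{1,\tilde v})^j\qquad(j\ge1).$$
\end{proposition}

We will verify the hypotheses of Proposition \ref{converse} for $r'=r_1$.

\subsection{The auxiliary representation}

Extend $F$ so that \S\ref{unitary} applies, $d$ is even, and $\pi$ is Iwahori-spherical above a set $S$ as in \S\ref{problems} and unramified elsewhere. Include the places above $v$ in $S$. Above $p$, choose crystalline characters $\chi_{\tilde v}$ with weights as in (S2), and with $b$ divisible enough for Lemma \ref{characters}. Take $b$ so large that at least $4n$ integers separate the two groups of weights at each embedding. At the rest of $S$ put $\chi_{\tilde v}=1$. This fixes the restrictions to $S$ of
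$$s=r\otimes\chi\qquad\mbox{and}\qquad t=r_1\otimes\chi.$$

Choose a Hilbert newform over $F^+$ of large parallel weight that is Steinberg at $S$ and unramified elsewhere. By \cite{NT26}, its symmetric powers give, after twisting by powers of $\omega$, classical representations $\rho_k$ of each dimension $k$. Extend $F$ so that the degree of the extension is divisible by $n_1$, the local degrees above $p$ are at least two, and the Frobenius eigenvalues of $t$, $t^*$ and the $\rho_k$ $(k\le n_1)$ above $p$ have integral valuation. Here valuations are normalized on the local field. Call the new field $F_0$.

For each $k\le n_1$, take $2n_1$ twists of $\rho_k$ by polarized algebraic characters. At each place of $S$, assign a different one of these to each indecomposable summand of $\WD(t\oplus t^*)^{\Fss}$, matching dimensions. Above $p$, we require that the slopes also match. This prescribes only the sum of the weights of the twisting character at that place. As the local degree is at least two, we can take the weights of different twists far apart from each other, and far outside the range of the weights of $s\oplus s^*$.

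Such summands contribute zero to $\chi(\,\cdot\,,t)$ in (\ref{flow}). Consider instead a polarized character whose weight lies between those of $s$ and $s^*$ at one real place, and far outside at the others. It contributes $n_1$ or $-n_1$, according to which half that place belongs to. The contribution of the complement of $t\oplus t^*$ in $s\oplus s^*$ is a multiple of $n_1$, of absolute value at most $2ndn_1$. Add characters of this kind to cancel it. Add one or two more characters with remote weights, so that the total rank is even.

Now take an extension $F/F_0$ of even degree. Choose it so that all these algebraic characters become crystalline above $p$ and unramified elsewhere, and so that the ratios of matched Frobenius eigenvalues become principal units.

Lemma \ref{characters} gives $\chi$; we prescribe general unramified values above $\ell$, so that (S1) holds. By Lemma \ref{regular}, and because inertia at the primes of $\chi$ separates $s$ from $s^*$, the sum $s\oplus s^*$ is a base point. Proposition \ref{start} gives an automorphic component $C$ through it.

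Finally, twist each auxiliary summand by $\psi'/\psi'^c$, where $\psi'$ comes from Lemma \ref{characters}, is unramified at all primes used so far, and has its own new primes of type I. Call the results $\eta_j$, and put
$$\eta=\bigoplus\eta_j,\qquad z=s\oplus s^*\oplus\eta=t\oplus z'\oplus t^*.$$
We prescribe the local values of the $\psi'$ so that the data already chosen for $C$ remain data for $z$, and so that the matched eigenvalues become equal. The last summand is a character $\psi$. For it we also prescribe ramification at $[E:\bQ_p]$ further primes with $q_w=1$, where $E$ contains all eigenvalues of the other summands, and we take $\log\psi$ to be $E$-valued. Then $z$ is a base point, and we have arranged the following.
\begin{enumerate}
\item[(A1)] $\chi(z',t)=\chi(z',t^*)=0$.
\item[(A2)] At each place of $S$, $\WD(t\oplus t^*)^{\Fss}$ is a direct summand of $\WD(\eta)$.
\item[(A3)] The values of $\psi$ on inertia at its own primes of type I generate a group whose closure is open in $\cO^\times$.
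\end{enumerate}

Each $\eta_j$ lies on an automorphic component for its own deformation problem. Indeed, it is rigid by \cite[Theorem A]{NT}, since symmetric powers of a non-CM form have enormous image. It lies in the closure of the finite order twists of a classical point, since an element of a group ring that is killed by all characters is zero. Now apply Proposition \ref{RT}.

\subsection{The local branches}

At $v\in S$, let $B_v^0$ be the local branch to which $C$ maps. Choose a branch $B_v$ of the local deformation space of $z$ that contains the direct sums $B_v^0\oplus B(\eta)$. The monodromy on $B_v^0$ might join $t$ to other constituents. The next lemma moves that monodromy onto $\eta$.

\begin{lemma}\label{swap}
$B_v$ contains $B(t)\oplus B'_v\oplus B(t^*)$ for some branch $B'_v$ of the local deformation space of $z'$.
\end{lemma}

\begin{proof}
We may work with pairs $(\Phi,N)$. Put $U=\WD(t\oplus t^*)$. By (A2), $\WD(z)=U\oplus U^{\Fss}\oplus U'$, with the middle summand inside $\eta$. There are pairs $U_1\cong U$ arbitrarily near $U^{\Fss}$ with the same $N$. Indeed, the indecomposable summands of $U^{\Fss}$ can be ordered so that maps between nonisomorphic ones go in one direction. So every unipotent automorphism has conjugates tending to the identity.

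The branch $B_v$ contains $U\oplus\tilde U_1\oplus U'$ for all $\tilde U_1$ near $U_1$ of the same type. The automorphism group of $U\oplus U_1\oplus U'$ is connected, so it preserves every branch at that point. It contains the exchange of $U$ and $U_1$. Hence $B_v$ contains $\tilde U\oplus U_1\oplus U'$ for all $\tilde U$ near $U$ of the same type.

Take $\tilde U$ general in $B(t)\oplus B(t^*)$. No eigenvalue ratio between two of the three blocks is then $1$ or $q_v^{\pm1}$. So every nearby pair is conjugate to a block diagonal one. Thus $B_v$ meets $B(t)\oplus Y_v(z')\oplus B(t^*)$ in a set of full dimension, at points arbitrarily near $z$. The lemma follows.
\end{proof}

\subsection{Raising the level}

Let $c_0\geq 0$ be such that the tangent space of $X^\square$ at $z$ has dimension at most $c_0+|Q|$ when $P=\emptyset$. This stays true when $Q$ is enlarged. Fix an integer $\mu>c_0+dn_1+2$.

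Choose $\gamma\in\Gamma^0$ with $\epsilon(\gamma)\ne1$, such that no ratio of two of its eigenvalues on the complement of $\psi$ is $\epsilon(\gamma)^j$ with $|j|\le2$. These conditions are Zariski open, and each is nonempty by the definition of a base point. For each constituent of $z$ other than $\psi$, choose an eigenvalue $\alpha$ of $\gamma$ on it. By (A3), for either sign we can multiply a power $\gamma^i$ by inertia elements of $\psi$ to obtain $g$ with $\psi(g)=\epsilon(g)^{\pm1}\alpha^i$. Let $P$ consist of $\mu$ ultraprimes for each such $g$. Thus every constituent is linked to $\psi$ by $\mu$ level raising primes in each direction.

From now on we enlarge $Q$ several times. We always take $A_w$ inside $s\oplus s^*$ or inside one $\eta_j$. In Lemma \ref{induced}, this is achieved by multiplying the representatives $g$ by inertia elements of type I. We assume the conclusions of Proposition \ref{rigid}, and of Lemma \ref{induced} with $C>|P|+dn_1+2$. By the argument of Lemma \ref{characters}, we may also assume that the deformation space of $\psi$ is smooth, with the $\psi(\phi_w)$ for $w\in P$ among its coordinates.

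The $f_w$ are then independent on the space of tangent vectors unramified at $P$. Hence, for $P''\subset P'\subset P$,
\begin{equation}\label{bound}
\dim\{y\in X^\square: f_w=0\ (w\in P'),\ N_w=0\ (w\notin P'')\}\le c_0+|Q|-|P'\smallsetminus P''|.
\end{equation}
Let $X_{P'}\subset X^\square$ be the locus that lies in $B_v$ at each $v\in S$, lies in the Steinberg branch at $P'$, and is unramified at $P\smallsetminus P'$.

\begin{lemma}\label{irreducible}
After enlarging $Q$, the germ $X_{P'}$ is irreducible whenever $|P\smallsetminus P'|\le1$.
\end{lemma}

\begin{proof}
A proper invariant subspace at a point of $X_{P'}$ separates $\psi$ from some other constituent. So $N_w=0$ for at least $\mu-1$ primes of $P'$. By (\ref{bound}) and Lemma \ref{induced}, the points that are reducible on $\Gamma^0$ lie in a subgerm of dimension less than $m^2+|Q|-1$.

Pull $X_{P'}$ back to the normalizations of the $B_v$. By (\ref{virtual}), the result is cut out in an irreducible germ by a number of equations that leaves dimension $m^2+|Q|$. Its branches have exactly this dimension, by Proposition \ref{rigid}. By Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}, any two are joined by a chain of branches whose successive intersections contain good points.

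Use Lemma \ref{detect} to kill $H^1_Q(\mathfrak{gl}_m(1))$ at general points of these branches and intersections. The new space is smooth over a normal space at those points, and so is normal there. Hence the old branches all lie in one new branch, and in no other. But every new branch contains an old one, by counting equations.
\end{proof}

\begin{lemma}\label{raise}
After enlarging $Q$, the image of $X_{P'}$ lies in $\cT$ whenever $|P\smallsetminus P'|\le1$.
\end{lemma}

\begin{proof}
Let $L$ have as blocks the $\eta_j$ and the constituents of a general point of $C$. They are all fixed by $*$. The product of $C$ with the automorphic components of the $\eta_j$ lifts to a branch of $X_L^\square$. By (c) and Proposition \ref{RT}, its image lies in $\cT$, and this stays true as $Q$ grows. The equations $f_w=0$ $(w\in P)$ can be solved for coordinates of $\psi$, so they define an irreducible subgerm $Z$. Apply Proposition \ref{generic} to $Z$. Take $\cZ_w=\{f_w=0\}$ at $P$, and at $v\in S$ take the branch of $Y_{L,v}$ containing the image of $Z$, which lies in $B_v$.

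Let $y_0$ be a general point of $Z'$. It is generic at $S$. All $\chi(W)$ vanish, so $X^\square$ is smooth over $\prod_{w\in P}\{N_wf_w=0\}$ at $y_0$. The centralizer of $y_0$ is finite, and acts on a slice only through signs on the $N_w$. So the branches of $X$ at $y_0$ are the images of the $X_{P'}$, for $P'\subset P$. The one with $P'=\emptyset$ lies in $\cT$. The branches for $P'$ and $P'\cup\{w\}$ meet generically in a node as in Proposition \ref{module}(3). By induction, they all lie in $\cT$. We can take $y_0$ arbitrarily near $z$, so Lemma \ref{irreducible} completes the proof.
\end{proof}

\subsection{Lowering the level}

Now let $L$ have the three blocks $t,z',t^*$. Let $P_1\subset P$ consist of the primes that link $\psi$ to $t$ or $t^*$. Take $\cZ_v=B(t)\oplus B_v'\oplus B(t^*)$ at $S$, and $\cZ_w=\{f_w=0\}$ at $P$. The latter is a divisor in $Y_{L,w}$ for $w\in P_1$, and a branch otherwise.

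By (\ref{virtual}), a branch $Z$ of the preimage of $\cZ$ in $X_L^\square$ has dimension at least $|Q|-dn_1-|P_1|$. By (\ref{bound}), the locus where the middle block is reducible has dimension at most $c_0+|Q|-|P_1|-\mu$, which is smaller. With Lemma \ref{induced}, this shows that a general point of $Z$ is good. Apply Proposition \ref{generic}.

As a last enlargement of $Q$, add two data $w_1,w_2$ with the same regular Frobenius and with $A_{w_i}=t\oplus t^*$. By duality there is a homomorphism $\kappa:\Gamma\to\bZ_p$ with $\kappa^c=-\kappa$ and $\kappa(\sigma_{w_1})\ne0$, which is unramified outside $\{w_1,w_2\}$ and trivial at all other members of $S\cup P\cup Q$.

Let $y_1=t'\oplus\sigma\oplus t'^*$ be a large general point of $Z'$. We can take it arbitrarily near $z$. It is generic at $S$ and at $P\smallsetminus P_1$. Put $a=dn_1/2\ge2$. By (A1) and Proposition \ref{generic}, a slice of $X^\square$ at $y_1$ is
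\begin{equation}\label{model}
(\mbox{smooth})\times\{(X_1,\dots,X_a,Y_1,\dots,Y_a)\}\times\prod_{w\in P_1}\{N_wf_w=0\}.
\end{equation}
The centralizer acts through $\bG_m$, with weight $2$ on the $X_i$, weight $-2$ on the $Y_i$, weights $\pm1$ on the $N_w$, and trivially on the other coordinates. The branches $C_{P'}$ of $X$ at $y_1$ are indexed by the subsets $P'\subset P_1$ at which they are Steinberg. By Lemmas \ref{swap} and \ref{raise}, $C_{P'}\subset\cT$ when $|P_1\smallsetminus P'|\le1$. Let $M$ be the module of Proposition \ref{module} at $y_1$.

\begin{lemma}\label{square}
$C_{P'}\subset\cT$ for every nonempty $P'\subset P_1$.
\end{lemma}

\begin{proof}
Otherwise take a maximal counterexample $P'$, and two primes $w,w'$ of $P_1$ outside it. Localize at the generic point of the intersection of the four branches between $P'$ and $P'\cup\{w,w'\}$. Since $P'\ne\emptyset$, the group $\bG_m$ acts freely there. So the completed local ring is
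$$K[[N,f,N',f']]/(Nf,N'f')$$
for a field $K$. It is Gorenstein, and $M$ has a perfect pairing with values in it. The module $M$ has rank one on $C_0=\{f=f'=0\}$, on $C_1=\{N=f'=0\}$ and on $C_2=\{f=N'=0\}$. It has rank zero on $C_3=\{N=N'=0\}$.

The reflexive hull of the image of $M$ at the generic point of $C_i$ is free. Let $m_i$ be a generator, and put $\beta_i=\langle m_i,m_i\rangle$. By Proposition \ref{module}(3), $M$ is free generically along $C_0\cap C_1$ and $C_0\cap C_2$. So $\beta_0$ is a unit. Along $C_1\cap C_3$, the module $M$ lives on one branch of a node, so the values of the pairing generate the ideal of the other branch. Thus $\beta_1$ is a unit times $N'$.

Along $C_0\cap C_1$, a generator of $M$ has the form $(u_0m_0,u_1m_1)$, with $u_0$ and $u_1$ units at that generic point. Its pairing with itself is a function on the node. So $u_0^2\beta_0=u_1^2\beta_1$ in $K((N'))$. The left side has even valuation and the right side has odd valuation, a contradiction.
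\end{proof}

\begin{lemma}\label{last}
$C_\emptyset\subset\cT$.
\end{lemma}

\begin{proof}
Suppose not. Choose $w\in P_1$ with $N_w$ of weight $1$. By (\ref{model}), $C_{\{w\}}$ is the product of a smooth germ with the cone of $(a+1)\times a$ matrices of rank at most one. The entries are the products of $N_w^2,X_1,\dots,X_a$ with $Y_1,\dots,Y_a$. The class group of this cone, and of its completion, is $\bZ$. The canonical class is the difference of the two sizes of the matrices, so it is a generator \cite[\S\S8--9]{BV}.

Remove the principal prime divisors $f_{w'}=0$ for $w'\in P_1\smallsetminus\{w\}$. This does not change the class group. On the complement, $M$ is supported on $C_{\{w\}}$ alone. There it is reflexive of rank one, with $M\cong\Hom(M,\omega)$. So the canonical class is divisible by two, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{main}}

A general point of $C_\emptyset$ is rigid and has the form $y=\sigma_1\oplus\sigma_2$, where $\sigma_1$ is an irreducible deformation of $t'\oplus t'^*$. Regard $t\oplus t^*$ as a base point, with $P=\emptyset$. Its data are the nonzero intersections $A_w\cap(t\oplus t^*)$. We claim that $\sigma_1$ lies in the closure of the classical points for this problem.

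By Lemma \ref{closure}(2) at $w_1$, the point $y$ lies in the closure of a family of classical points that decompose as $\rho_1\oplus\rho_2$, with $\rho_1|_{w_1}=A_{w_1}$. By (a) and (b), we may assume that $(\sigma_1,\sigma_2)$ lies in the closure of the pairs $(\rho_1,\rho_2)$, and that each $\rho_1$ is a Galois point for $t\oplus t^*$. In particular $\rho_1$ is unramified at $P$, because no two eigenvalues of $\sigma_1(\phi_w)$ have ratio $q_w$. It remains to make $\rho_1$ classical.

Let $u$ be the function of Proposition \ref{RT}(1) at $y$, multiplied by $h_{w_1}h_{w_2}$. Its value at $\sigma_1\zeta^\kappa\oplus\sigma_2$ is a nonzero power series in $\zeta-1$ with bounded coefficients. So we can choose a $p$-power root of unity $\zeta$ such that the values at $\zeta$ and $\zeta^{-1}$ are nonzero, and $\lambda=\zeta^\kappa$ is ramified at $w_1$. This $\lambda$ is an ultraproduct of polarized characters of $G_F$ of finite order. By (a), we may assume that $u\ne0$ at both $\rho_1\lambda^{\pm1}\oplus\rho_2$. These are Galois points, so they are classical. Now
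$$(\rho_1\lambda\oplus\rho_2)\oplus(\rho_1\lambda^{-1}\oplus\rho_2)\lambda=(\rho_1\oplus\rho_2)\oplus(\rho_1\oplus\rho_2)\lambda .$$
By the uniqueness of cuspidal constituents, $\rho_1\lambda\oplus\rho_2=\rho'\lambda\oplus\rho''$, where $\rho'$ and $\rho''$ are classical subrepresentations of $\rho_1\oplus\rho_2$.

A constituent of $\rho_1$ does not occur in $\rho_2$, by Hodge--Tate weights. It does not occur in $\rho_1\lambda$, by inertia at $w_1$. So $\rho''\subset\rho_2$. In the same way $\rho'\subset\rho_1$. Comparing dimensions gives $\rho_1=\rho'$, and the claim follows.

We now apply Proposition \ref{converse} to $r'=r_1$ and the points $t'\oplus t'^*$. They are large. They satisfy (1) because $y_1$ is good and is general in $B(t)\oplus B_v'\oplus B(t^*)$. They satisfy (2) because their dual Selmer groups embed in those of $y_1$, which vanish. The claim gives (3). So $r_1$ is $\nu$-automorphic, which is the assertion of Proposition \ref{main}. \qed

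\section{Proof of the main theorems}

\begin{theorem}
Let $F$ be a CM or totally real field, and let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\bA_F)$. Then $r_{p,\imath}(\pi)$ is irreducible, and for every finite place $v$ of $F$,
$$\WD(r_{p,\imath}(\pi)|_{G_{F_v}})^{\Fss}\cong\imath^{-1}\rec_{F_v}(\pi_v|\det|_v^{(1-n)/2}).$$
\end{theorem}

\begin{proof}
We prove irreducibility, and equality in (\ref{ranks}), by induction on $n$. The case $n=1$ is class field theory.

Let $F'/F$ be cyclic of prime degree, with $F'$ an imaginary CM field. If the base change of $\pi$ is cuspidal, then both assertions for it imply those for $\pi$. Otherwise $r(\pi)|_{G_{F'}}$ is the sum of the conjugates of some $r(\pi')$, with $\pi'$ regular algebraic and cuspidal of smaller rank. These are irreducible by induction, distinct, and permuted transitively. So $r(\pi)$ is irreducible. Equality in (\ref{ranks}) also follows by induction.

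We may therefore assume that $F$ is imaginary and that $\pi$ stays cuspidal over every solvable extension. Pass to a solvable extension over which $r(\pi)$ has as many constituents as possible. Section \ref{split} then applies.

A constituent of dimension one is de Rham by Theorem \ref{ss}, and hence automorphic. Apply Proposition \ref{main} to the other constituents in turn. We reach a solvable extension over which all of them are automorphic. Since $\pi$ is still cuspidal there, \cite{JS} shows that there is only one. So $r(\pi)$ is irreducible.

Finally, apply Proposition \ref{main} with $r_1=r(\pi)$. Then $\pi_1$ is the base change of $\pi$. The inequality of that proposition forces equality in (\ref{ranks}) at both places above $v_0$, and one of these lies above any given place of $F$ over $v$.
\end{proof}

\end{document}
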